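\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Uniqueness of tangent cones away from codimension five]{Uniqueness of tangent cones away from codimension five under a two-sided Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a noncollapsed limit of $n$-manifolds with bounded Ricci curvature has unique tangent cones outside a set of Hausdorff dimension at most $n-5$. More precisely, away from such a set, every tangent cone at a point is one and the same quotient $\Real^{n-4}\times\Real^4/\Gamma$. For this class of spaces, this proves a conjecture of Colding and Naber in a stronger form. The last step uses a continuity argument from the treatment of high multiplicity tangent flows by Bernstein and Wang.
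\end{abstract}
\maketitle

\section{Introduction}
A \emph{noncollapsed limit with bounded Ricci curvature} is a pointed Gromov--Hausdorff limit $(X,d,p)$ of complete Riemannian $n$-manifolds $(M_i,g_i,p_i)$ with
\begin{equation}\label{eq:class}
|\Ric_{g_i}|\le n-1\qquad\text{and}\qquad \inf_i\Vol B_1(p_i)>0.
\end{equation}
Noncollapsed limits of Einstein manifolds are the main examples. A \emph{tangent cone} at $x\in X$ is a limit of $(X,r_j^{-1}d,x)$ for some sequence $r_j\to0$. Cheeger--Colding \cite{CC1,CC2} showed that tangent cones are metric cones. By Cheeger--Naber \cite{CN2}, the singular set of $X$ has dimension at most $n-4$, and its top stratum is modeled on the cones
\[
C_\Gamma=\Real^{n-4}\times\Real^4/\Gamma,
\]
where $\Gamma\subset O(4)$ is a finite group acting freely on $\mathbb S^3$. To what extent a tangent cone depends on the sequence $r_j$ is a long-standing question.

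This question has an analogue in mean curvature flow. Bernstein--Wang \cite{BW} observed that the plane, the cylinder and the sphere remain rigid among self-shrinkers of bounded genus when they carry an integer multiplicity. They carried this rigidity from scale to scale, and concluded that one such tangent flow determines the others up to rotation. The cone $C_\Gamma$ resembles a plane of multiplicity $1/|\Gamma|$. We obtain the following.

\begin{thm}\label{thm:main}
Let $n\ge5$ and let $X$ be a limit of manifolds satisfying \eqref{eq:class}. There is a set $\mathcal E\subset X$ of Hausdorff dimension at most $n-5$ with the following property. For each $x\in X\setminus\mathcal E$ there are $\Gamma$ and $\gamma>0$ such that every tangent cone at $x$ is isometric to $C_\Gamma$ and
\[
\cH^n(B_r(x))=\left(|\Gamma|^{-1}+O(r^\gamma)\right)\omega_nr^n\qquad\text{as }r\to0.
\]
\end{thm}

Uniqueness at a given point is known for Einstein limits when one tangent cone has a smooth cross-section. This is due to Colding--Minicozzi \cite{CM}, following Cheeger--Tian \cite{CT}, and it does not apply to a singular $C_\Gamma$ when $n\geq 5$. Uniqueness also holds for limits of polarized K\"ahler--Einstein manifolds, by Donaldson--Sun \cite{DS}. For general limits satisfying \eqref{eq:class}, the best result we know of is that of Jiang--Naber \cite{JN}, reproved by Cheeger--Jiang--Naber \cite{CJN}: tangent cones are unique outside a set of $\cH^{n-4}$-measure zero. That leaves open whether the exceptional set has smaller dimension than the singular set.

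Theorem \ref{thm:main} gains a full dimension. Colding--Naber \cite{CoN} constructed examples of nonuniqueness under a lower Ricci bound. They conjectured that the points with non-homeomorphic tangent cones form a set of dimension at most $n-5$; see also \cite{N} for related problems. The theorem proves this conjecture under a two-sided bound, with isometry in place of homeomorphism. We do not prove uniqueness at the points of $\mathcal E$.

The proof consists of a gap statement which identifies the multiplicity, followed by an argument across scales. This outline resembles that of \cite{BW}, whose continuity argument we use in the last step. We do not know whether $C_\Gamma$ is isolated among Ricci-flat cones in general; compare the question raised by Ozuch \cite{O}. Our gap statement, Corollary \ref{cor:gap}, is instead quantitative. It says that if enough nearby points are almost vertices, then the volume ratio differs from $1/|\Gamma|$ by at most a constant times their volume pinching. The linear dependence is essential, and it is obtained with no information about what bubbles off along the singular set.

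Several other ideas are borrowed. Sharp Hessian bounds from pinching at several points appear in \cite{CJN}, with an entropy in place of the volume ratio. Scalar curvature is used to compute a density up to quadratic errors in \cite{CM}, for smooth cross-sections. The alternative between decay and lower dimensionality goes back to Simon \cite{S}, and the counting of bad scales to Cheeger--Naber \cite{CN1}. That fast decay of a monotone quantity forces uniqueness was shown by Colding \cite{C2}. We prove the version we need using Gromov's distributions of distances \cite{G}.

\section{Notation}
Throughout, $n\ge5$ and $k=n-4$. Points of $\Real^n=\Real^k\times\Real^4$ are written $(y,z)$. The letter $\Gamma$ denotes a finite subgroup of $O(4)$ acting freely on $\mathbb S^3$, and $C_\Gamma$ is pointed at the origin. Manifolds are complete and connected, $d_x$ is the distance to $x$, and repeated indices are summed.

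For $0<\delta\le1$, let $V_\delta(r)$ be the volume of a ball of radius $r$ in the simply connected $n$-manifold of curvature $-\delta^2$. On a manifold with $|\Ric|\le(n-1)\delta^2$, or on a noncollapsed limit of such manifolds, set
\[
\cV(x,r)=\frac{\cH^n(B_r(x))}{V_\delta(r)}\qquad\text{and}\qquad\Theta(x)=\lim_{r\to0}\cV(x,r).
\]
By the Bishop--Gromov inequality, $\cV(x,r)$ is nonincreasing in $r$ and at most one. On $X$ we take $\delta=1$. The rescaled space $(X,\delta^{-1}d)$ is then a limit with bound $(n-1)\delta^2$, and its volume ratio at radius $r$ is $\cV(x,\delta r)$.

We use the following known facts.
\begin{enumerate}
\item[(F1)] Under noncollapsed convergence with a lower Ricci bound, the measures $\cH^n$ converge, and so do the volumes of balls \cite{C1,CC2}.
\item[(F2)] Let $Z$ be a noncollapsed limit of manifolds with $|\Ric|\to0$. If $r^{-n}\cH^n(B_r(x))$ is constant in $r$, then $Z$ is a metric cone with vertex $x$. Such a cone is a product $\Real^\ell\times C'$, where $C'$ is a cone with vertex $o$ that contains no line. Its set of vertices is $\Real^\ell\times\{o\}$ \cite{CC1,CN1}. This applies to every tangent cone of $X$ at a point $x$, and the volume ratio of the cone is $\Theta(x)$.
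\item[(F3)] If $\ell\ge k$ in (F2), then $Z$ is some $C_\Gamma$. Indeed, by \cite{CN2,A}, the cross-section of the four-dimensional factor is a smooth Einstein three-manifold. The set $S^{n-5}$ of points of $X$ at which no tangent cone has $\ell\ge k$ has Hausdorff dimension at most $n-5$ \cite{CC2}.
\item[(F4)] Under \eqref{eq:class}, the set $\{\Theta=1\}$ is an open $C^{1,1/2}$ Riemannian manifold. If manifolds with $|\Ric|\to0$ converge to $C_\Gamma$, then on compact subsets of $\{z\ne0\}$ the convergence is realized by smooth embeddings along which the metrics converge in $C^{1,1/2}$ \cite{A,CC2}.
\end{enumerate}
We also use standard estimates on noncollapsed balls with a lower Ricci bound: the Sobolev and Poincar\'e inequalities, the Cheng--Yau gradient estimate, the existence of cutoff functions with bounded Laplacian, and the segment inequality. See \cite{Ch,SC}.

\section{A Rigidity Property of Flat Orbifold Cones}
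We begin by regularizing the distance function, with errors that are linear in the volume pinching.

\begin{lem}\label{lem:poisson}
Suppose that $|\Ric_M|\le(n-1)\delta^2$, that $\cV(x,1)\ge\nu>0$ and that $B_{60}(x)\ne M$. Set $\eps=\delta^2+\cV(x,1)-\cV(x,60)$. If $\phi\in C^1_c([0,60))$ is constant on $[0,1]$, then
\begin{equation}\label{eq:radial}
\left|\int_M\phi(d_x)-\cV(x,1)\int_{\Real^n}\phi(|\cdot|)\right|\le C(n,\phi)\,\eps.
\end{equation}
Moreover, there is a smooth function $v$ on $B_{50}(x)$ with $\Delta v=n$ such that $|v|+|\nabla v|\le C$ on $B_{40}(x)$ and, with $q=v-d_x^2/2$,
\begin{equation}\label{eq:poisson}
\int_{B_{40}(x)}\Big(|q|+|\nabla q|+\big||\nabla v|^2-2v\big|\Big)+\int_{B_{20}(x)}|\Hess v-g|^2\le C\eps.
\end{equation}
Here $C=C(n,\nu)$.
\end{lem}
\begin{proof}
We have $\int_M\phi(d_x)=-\int_1^{60}\phi'(t)\Vol B_t(x)\,dt$, and $\Vol B_t(x)=\cV(x,1)\omega_nt^n+O(\eps)$ for $1\le t\le60$. This gives \eqref{eq:radial}.

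By Laplacian comparison, $m=n+C\delta^2-\Delta(d_x^2/2)$ is a nonnegative measure on $B_{60}(x)$. Choose a smooth $\eta\geq 0$, compactly supported in $[0,60)$ and equal to one on $[0,50]$. Then
\[
m(B_{50}(x))\le\int\eta(d_x)\,dm=\int_M\big(n\eta(d_x)+d_x\eta'(d_x)\big)+O(\delta^2)\le C\eps.
\]
The last step is \eqref{eq:radial}, since the corresponding Euclidean integral vanishes.

Write $W=W^{1,2}_0(B_{50}(x))$. Let $q\in W$ solve $\Delta q=n-\Delta(d_x^2/2)$, and put $v=d_x^2/2+q$. As $\Delta q$ has total variation at most $C\eps$, every bounded $\varphi\in W$ satisfies
\[
\left|\int\nabla q\cdot\nabla\varphi\right|\le C\eps\|\varphi\|_{\infty}.
\]
Since $B_{60}(x)\neq M$, the Sobolev inequality holds on $W$ with a uniform constant. By the usual iteration \cite[Theorem 8.16]{GT}, the solution $\varphi\in W$ of $-\Delta\varphi=f-\Div Y$ therefore satisfies $\|\varphi\|_\infty\le C(\|f\|_\infty+\|Y\|_\infty)$. In particular $|q|\le C$. Testing the equation for $\varphi$ with $q$ gives
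\[
\int (fq+Y\cdot\nabla q)\le C\eps(\|f\|_\infty+\|Y\|_\infty)
\]
for all bounded $f$ and $Y$. Hence $\int(|q|+|\nabla q|)\le C\eps$.

The Cheng--Yau estimate, applied to the harmonic function $v-nt^2/2$ on $B_{50}(x)\times\Real$, bounds $|\nabla v|$ on $B_{40}(x)$. There, $w=|\nabla v|^2-2v$ satisfies $|w|\le C(|q|+|\nabla q|)$ almost everywhere. Finally, Bochner's formula reads
\[
\Delta w=2|\Hess v-g|^2+2\Ric(\nabla v,\nabla v).
\]
Integrating this against a cutoff function with bounded Laplacian completes the proof.
\end{proof}

From here through Proposition \ref{prop:volume}, we fix a sequence of manifolds $M=M_i$ with $|\Ric|\le(n-1)\delta^2$, where $\delta=\delta_i\to0$, and points $x_0,\dots,x_k\in M_i$. We assume that:
\begin{itemize}
\item $(M_i,x_0)$ converges to $C_\Gamma$, where $N=|\Gamma|\ge2$;
\item for $1\leq j\leq k$, the point $x_j$ converges to $(p_j,0)$, where $p_1,\dots,p_k$ is a basis of $\Real^k$ and $|p_j|\le2$.
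\end{itemize}
We suppress the index $i$, take it to be large, and set
\[
B=B_{10}(x_0),\qquad \eps=\delta^2+\max_{0\le j\le k}\big(\cV(x_j,1)-\cV(x_j,60)\big).
\]
By (F1), $\eps\to0$. The constants implicit in $O(\cdot)$ may depend on the sequence and on fixed test functions, but not on $i$. The indices $\alpha,\beta$ run from $1$ to $k$, and $\mu,\sigma$ run from $0$ to $k$.

\begin{lem}\label{lem:functions}
Let $u_0=v$ be given by Lemma \ref{lem:poisson} at $x_0$. There are harmonic functions $u_\alpha$ on $B$, with uniformly bounded gradients and converging uniformly to $y_\alpha$, for which the following holds. Let $H_\mu$ be the trace-free Hessian of $u_\mu$, and set
\[
w_{00}=|\nabla v|^2-2v,\quad w_{0\alpha}=\nabla v\cdot\nabla u_\alpha-u_\alpha,\quad w_{\alpha\beta}=\nabla u_\alpha\cdot\nabla u_\beta-\delta_{\alpha\beta}.
\]
Then
\begin{equation}\label{eq:w}
\int_B\big(|H_\mu|^2+w_{\mu\sigma}^2+|\nabla w_{\mu\sigma}|^2+|\Delta w_{\mu\sigma}|\big)=O(\eps).
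\end{equation}
\end{lem}
\begin{proof}
Let $v_j$ be given by Lemma \ref{lem:poisson} at $x_j$. By \eqref{eq:poisson} and the gradient bound, $v_j$ converges uniformly on $B$ to $(|y-p_j|^2+|z|^2)/2$. Thus $v_j-v$ is harmonic, has Hessian $O(\sqrt\eps)$ in $L^2(B)$, and converges to $|p_j|^2/2-p_j\cdot y$. Fixed affine combinations of these functions give harmonic functions $u_\alpha\to y_\alpha$. One computes
\[
\nabla w_{\mu\sigma}=H_\mu(\nabla u_\sigma)+H_\sigma(\nabla u_\mu),\qquad
\Delta w_{\mu\sigma}=2H_\mu\cdot H_\sigma+2\Ric(\nabla u_\mu,\nabla u_\sigma).
\]
This bounds every term in \eqref{eq:w} except $w_{\mu\sigma}^2$. The bound for $w_{00}^2$ follows from \eqref{eq:poisson}, since $w_{00}$ is bounded.

By the Poincar\'e inequality, each remaining entry is within $O(\sqrt\eps)$ of its mean in $L^2(B)$. These means tend to zero, because (F4) and Schauder estimates show that the $u_\mu$ converge in $C^2$ away from $\{z=0\}$. Applying to $(u_\alpha)$ a linear map that tends to the identity, we make the means of the $w_{\alpha\beta}$ vanish. Adding constants that tend to zero, we then make the means of the $w_{0\alpha}$ vanish.
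\end{proof}

Write $u=(u_1,\dots,u_k)$, $s=v-|u|^2/2$ and $F=(u,s)$. Then $F$ converges uniformly to $(y,|z|^2/2)$, and
\[
\nabla u_\alpha\cdot\nabla u_\beta=\delta_{\alpha\beta}+a_{\alpha\beta},\quad
\nabla u_\alpha\cdot\nabla s=b_\alpha,\quad|\nabla s|^2=2s+c,\quad\Delta s=4-\tau,
\]
where
\[
a_{\alpha\beta}=w_{\alpha\beta},\quad b_\alpha=w_{0\alpha}-w_{\alpha\beta}u_\beta,\quad
c=w_{00}-2w_{0\alpha}u_\alpha+w_{\alpha\beta}u_\alpha u_\beta,\quad\tau=a_{\alpha\alpha}.
\]

A \emph{test function} is a smooth function $\varphi(y,s)$ on $\Real^k\times[-1,\infty)$ that vanishes outside a compact subset of $\{|y|^2+2s<100\}$. Subscripts on test functions denote partial derivatives. The function $\varphi\circ F$ has compact support in $B$, and we put
\[
\av{\varphi}=\int_B\varphi\circ F,\qquad\av{\varphi}_0=\frac1N\int_{\Real^n}\varphi(y,|z|^2/2)\,dy\,dz.
\]
Factors such as $a_{\alpha\beta}$ inside the brackets are simply included in the integrand. Define
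\[
L=\Delta_y+2s\,\partial_s^2+4\,\partial_s\qquad\text{and}\qquad\cL=L-2\,\partial_s.
\]
Thus $L$ is the Laplacian of $\Real^n$ acting on $O(4)$-invariant functions, and
\begin{equation}\label{eq:chain}
\Delta(\varphi\circ F)=L\varphi+a_{\alpha\beta}\varphi_{\alpha\beta}+2b_\alpha\varphi_{\alpha s}+c\,\varphi_{ss}-\tau\varphi_s.
\end{equation}
Our aim is to show that $\av{\cL\kappa}=\av{\cL\kappa}_0+O(\eps)$, although the individual error terms are only $O(\sqrt\eps)$. The next lemma lets us move the support of $\kappa$ away from the singular set.

\begin{lem}\label{lem:axis}
For every test function $\psi$, we have $\av{\cL\,\partial_s(s\psi)}=O(\eps)$ and $\av{\cL\,\partial_s(s\psi)}_0=0$.
\end{lem}
\begin{proof}
Write $\equiv$ for equality up to $O(\eps)$. By \eqref{eq:chain} and \eqref{eq:w}, every test function $\varphi$ satisfies
\[
\av{w_{\mu\sigma}L\varphi}\equiv\int_Bw_{\mu\sigma}\,\Delta(\varphi\circ F)=\int_B(\varphi\circ F)\,\Delta w_{\mu\sigma}\equiv0.
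\]
Apply this to $\varphi$, $y_\beta\varphi$ and $y_\alpha y_\beta\varphi$, and use $L(y_\beta\varphi)=y_\beta L\varphi+2\varphi_\beta$. The result is
\begin{equation}\label{eq:three}
\av{\tau L\varphi}\equiv0,\qquad\av{b_\alpha L\varphi}\equiv2\av{a_{\alpha\beta}\varphi_\beta},\qquad
\av{cL\varphi}\equiv\av{4b_\alpha\varphi_\alpha-2\tau\varphi}.
\end{equation}
The divergence theorem, applied to $(\varphi\circ F)\nabla s$ and to $(\psi_\alpha\circ F)\nabla u_\alpha$, gives
\begin{equation}\label{eq:div}
\av{2s\varphi_s+4\varphi}=\av{\tau\varphi-b_\alpha\varphi_\alpha-c\,\varphi_s},\qquad
\av{\Delta_y\psi}=-\av{a_{\alpha\beta}\psi_{\alpha\beta}+b_\alpha\psi_{\alpha s}}.
\end{equation}
Now take $\varphi=\frac12\cL\psi=\frac12L\psi-\psi_s$. Direct differentiation shows that
\[
\cL\,\partial_s(s\psi)=2s\varphi_s+4\varphi-\Delta_y\psi,\qquad
\varphi_\alpha=\tfrac12L\psi_\alpha-\psi_{\alpha s},\qquad\varphi_s=\tfrac12L\psi_s.
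\]
By \eqref{eq:three},
\begin{gather*}
\av{\tau\varphi}\equiv-\av{\tau\psi_s},\qquad
\av{b_\alpha\varphi_\alpha}\equiv\av{a_{\alpha\beta}\psi_{\alpha\beta}-b_\alpha\psi_{\alpha s}},\\
\av{c\,\varphi_s}\equiv\av{2b_\alpha\psi_{\alpha s}-\tau\psi_s}.
\end{gather*}
Substituting these into \eqref{eq:div} yields $\av{2s\varphi_s+4\varphi}\equiv\av{\Delta_y\psi}$, which is the first claim. The second holds because $2s\varphi_s+4\varphi-\Delta_y\psi$ is a divergence on $\Real^n$.
\end{proof}

Away from the singular set we compare the metric with the flat one directly. Let $T=\{|y|\le2,\ 1\le|z|\le2\}\subset\Real^n$, and let $e$ denote the Euclidean metric.

\begin{lem}\label{lem:coords}
There is a $\Gamma$-invariant neighborhood $U$ of $T$, depending on $i$, and a diffeomorphism from $U/\Gamma$ onto an open subset of $B$ containing $F^{-1}(\{|y|\le2,\ \frac12\le s\le2\})$, in which $F=(y,|z|^2/2)$ and $g=e+h$. Here $h\to0$ uniformly and
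\[
\int_U\big(|h|^2+|\partial h|^2\big)=O(\eps).
\]
\end{lem}
\begin{proof}
Choose a smooth convex domain $\Omega_0$, relatively compact in $\{(y,r):r>0,\ |y|^2+r^2<81\}$, which contains $\{|y|\le2,\ 1\le r\le2\}$. Let $\Omega=\{(y,z):(y,|z|)\in\Omega_0\}$, a smooth domain with the homotopy type of $\mathbb S^3$. By (F4), we may regard $g$ as a smooth $\Gamma$-invariant metric on a fixed neighborhood of $\overline\Omega$ that converges to $e$ in $C^{1,1/2}$. On this neighborhood the $u_\mu$ are $\Gamma$-invariant and converge in $C^2$.

\emph{Step 1: $\int_\Omega|\Rm|^2=O(\eps)$.} The Ricci identity gives $|\Rm(\nabla u_\mu,\cdot,\cdot,\cdot)|\le C|\nabla H_\mu|$. The $k+1$ vectors $\nabla u_\mu$ are uniformly independent, and their orthogonal complement has dimension three. The restriction of $\Rm$ to this complement is determined by its Ricci contraction. That contraction differs from $\Ric$ by components which have just been estimated. Therefore
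\begin{equation}\label{eq:Rm}
|\Rm|\le C\Big(\delta^2+\sum_\mu|\nabla H_\mu|\Big).
\end{equation}
Since $\Delta u_\mu$ is constant, commuting derivatives gives $\Delta H_\mu=\Rm*H_\mu+\nabla\Ric*\nabla u_\mu$. Let $\chi$ be a cutoff function equal to one on $\Omega$. Pair the equation with $\chi^2H_\mu$ and integrate by parts, in the last term as well. As $H_\mu$ is bounded on the support of $\chi$, we obtain
\[
\int\chi^2|\nabla H_\mu|^2\le C\int\chi^2|\Rm||H_\mu|+O(\eps).
\]
Summing over $\mu$ and using \eqref{eq:Rm} and Young's inequality gives $\int\chi^2|\nabla H_\mu|^2=O(\eps)$. The claim now follows from \eqref{eq:Rm}.

\emph{Step 2: there are smooth $\Gamma$-equivariant maps $\zeta:\overline\Omega\to\Real^4$ with $\zeta\to z$ in $C^2$ and $\int_\Omega|\Hess_g\zeta|^2=O(\eps)$.} Let $K=d^*G$, where $G$ is the Green operator of the Euclidean Hodge Laplacian on $\Omega$ with absolute boundary conditions. Since $H^1(\Omega)=H^2(\Omega)=0$, we have $dK+Kd=\mathrm{id}$ on one-forms. The operator $K$ commutes with $\Gamma$ and preserves smoothness on $\overline\Omega$. It is bounded from $L^2$ to $W^{1,2}$ and from $C^{0,1/2}$ to $C^{1,1/2}$; see \cite[Chapter 7]{M}.

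Let $\omega_l^m$ be the connection one-forms of $g$ in the Euclidean coordinates. They tend to zero in $C^{0,1/2}$. By the contraction principle, there is a unique $\Real^4$-valued one-form $\xi$ whose components solve
\[
\xi_l=(dz)_l+K(\omega_l^m\xi_m).
\]
It is smooth, it is equivariant by uniqueness, and it tends to $dz$ in $C^{1,1/2}$. The components $\theta_l=d\xi_l-\omega_l^m\xi_m$ of $\nabla\xi$ satisfy
\[
\theta_l=-Kd(\omega_l^m\xi_m)=Kd\theta_l,\qquad d\theta_l=\omega_l^m\wedge\theta_m+\Rm*\xi.
\]
Hence $\|\nabla\xi\|_{L^2}\le o(1)\|\nabla\xi\|_{L^2}+C\|\Rm\|_{L^2}$, and so $\|\nabla\xi\|_{L^2}=O(\sqrt\eps)$.

Set $\zeta=K\xi$, so that $d\zeta=\xi-Kd\xi$. The form $d\xi$ is the skew part of $\nabla\xi$. It is thus $O(\sqrt\eps)$ in $L^2$ and tends to zero in $C^{0,1/2}$. Since $\Gamma$ fixes no nonzero vector of $\Real^4$, every equivariant $\Real^4$-valued function on $\Omega$ has Euclidean mean zero. In particular $\zeta-z$ has mean zero, and the claim follows.

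\emph{Step 3: the coordinates.} Write $\approx$ for equality up to $O(\sqrt\eps)$ in $W^{1,2}(\Omega)$. All the quantities compared below are bounded in $C^1$, so this relation is preserved by products. The functions
\[
\nabla\zeta^p\cdot\nabla\zeta^{p'},\qquad\nabla\zeta^p\cdot\nabla u_\alpha,\qquad\nabla\zeta^p\cdot\nabla v-\zeta^p\qquad(1\le p,p'\le4)
\]
have gradients $O(\sqrt\eps)$ in $L^2$, so each is $\approx$ its mean. The last two families have mean zero by equivariance. The mean of the first is a matrix that commutes with $\Gamma$ and tends to the identity. We multiply $\zeta$ by the inverse square root of this matrix.

Together with \eqref{eq:w}, this shows that the Gram matrix of $(du,d\zeta)$ is $\approx I$, that $\nabla s\cdot\nabla u_\alpha\approx0$, and that $\nabla s\cdot\nabla\zeta^p\approx\zeta^p$. It follows that $ds\approx\zeta^pd\zeta^p$, and then that $2s\approx|\nabla s|^2\approx|\zeta|^2$. So $s-|\zeta|^2/2$ is $O(\sqrt\eps)$ in $W^{2,2}(\Omega)$. Consequently the map
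\[
\Phi=\big(u,\sqrt{2s}\,\zeta/|\zeta|\big)
\]
differs from $(u,\zeta)$ by $O(\sqrt\eps)$ in $W^{2,2}$, and the Gram matrix of $d\Phi$ is also $\approx I$. The map $\Phi$ is equivariant and tends to the identity in $C^2$. It is therefore a diffeomorphism onto a neighborhood $U$ of $T$, and it gives the required coordinates. The assertion about $F^{-1}$ follows from the uniform convergence of $F$ on $B$.
\end{proof}

\begin{lem}\label{lem:off}
If the test function $\kappa$ is supported in $\{|y|\le2,\ \frac12\le s\le2\}$, then $\av{\cL\kappa}=\av{\cL\kappa}_0+O(\eps)$.
\end{lem}
\begin{proof}
We work in the coordinates of Lemma \ref{lem:coords} and use $\equiv$ as before. Traces and the Hessian $D^2$ are Euclidean. For $\varphi$ supported where $\kappa$ is, expanding the volume form gives
\begin{equation}\label{eq:volform}
\av{\varphi\tr h}_0\equiv2\av\varphi-2\av\varphi_0.
\end{equation}
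The scalar curvature has the expansion
\[
\Scal\sqrt{\det g}=\partial_l\partial_mh_{lm}-\partial_l\partial_l\tr h+\partial_l\big(O(|h||\partial h|)\big)+O(|\partial h|^2).
\]
Since $\Scal=O(\delta^2)$, integrating against $\kappa$ yields
\begin{equation}\label{eq:scal}
\av{D^2\kappa\cdot h-(L\kappa)\tr h}_0\equiv0.
\end{equation}
Up to $O(|h|^2)$, we have $a_{\alpha\beta}=-h_{\alpha\beta}$, $b_\alpha=-h(\partial_{y_\alpha},z)$ and $c=-h(z,z)$. Also $D^2s=e-dy_\alpha\otimes dy_\alpha$. Comparing with \eqref{eq:chain}, we find
\[
D^2\kappa\cdot h=\big(L\kappa-\Delta_g(\kappa\circ F)\big)+\kappa_s\tr h+O(|h|^2).
\]
The term in parentheses is $O(|h|)$. Up to $O(\eps)$, it may therefore be integrated against the volume form of $g$, which gives $\av{L\kappa}$. So \eqref{eq:scal} and \eqref{eq:volform} imply
\[
0\equiv\av{L\kappa}+\av{(\kappa_s-L\kappa)\tr h}_0\equiv\av{L\kappa}+2\av{\kappa_s-L\kappa}-2\av{\kappa_s-L\kappa}_0.
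\]
As $\av{L\kappa}_0=0$, the right-hand side equals $\av{\cL\kappa}_0-\av{\cL\kappa}$.
\end{proof}

The two estimates together determine the volume ratio.

\begin{prop}\label{prop:volume}
Along the sequence fixed above, $\cV(x_0,1)=1/N+O(\eps)$.
\end{prop}
\begin{proof}
Fix $f\in C^\infty_c((\frac12,2))$ with $f\ge0$ and $\int f=1$. Set
\[
\kappa(y,s)=f\big(s+|y|^2/2\big),\qquad\tilde\kappa(y,s)=f(s)\int_0^\infty\kappa(y,t)\,dt,
\]
and $\psi(y,s)=\int_0^1(\kappa-\tilde\kappa)(y,ts)\,dt$. Then $\kappa-\tilde\kappa=\partial_s(s\psi)$. The function $\psi$ vanishes if $s\ge2$ or $|y|^2\ge6$, so it is a test function. Lemma \ref{lem:axis}, applied to $\psi$, and Lemma \ref{lem:off}, applied to $\tilde\kappa$, give
\[
\av{\cL\kappa}=\av{\cL\kappa}_0+O(\eps).
\]
Now $\cL\kappa=\phi(s+|y|^2/2)$, where $\phi(t)=2tf''(t)+(n-2)f'(t)$. Put $I=\int_{\Real^n}\phi(|\cdot|^2/2)$, so that $\av{\cL\kappa}_0=I/N$. Two integrations by parts show that $I$ is a positive multiple of $\int f(t)\,t^{n/2-2}dt$, so $I>0$. On the other hand, \eqref{eq:poisson} and \eqref{eq:radial} give
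\[
\av{\cL\kappa}=\int_B\phi(v)=\int_M\phi(d_{x_0}^2/2)+O(\eps)=\cV(x_0,1)\,I+O(\eps).\qedhere
\]
\end{proof}

By compactness we arrive at the gap statement. For $0<\lambda<1$, let $Q(\lambda)$ be the least integer with $Q(\lambda)\ge(5/\lambda)^{k-1}$.

\begin{cor}\label{cor:gap}
Given an integer $N\ge2$ and $0<\lambda<1$, there is $A=A(n,N,\lambda)\ge60$ with the following property. Let $M$ be a manifold with $|\Ric|\le(n-1)\delta^2$, or a noncollapsed limit of such manifolds. Let $x_0,\dots,x_{Q(\lambda)}\in M$ have mutual distances in $(\lambda,2)$, and set
\[
P=\max_j\big(\cV(x_j,1/A)-\cV(x_j,A)\big).
\]
If $\delta$, $P$ and $|\cV(x_0,1)-1/N|$ are all less than $1/A$, then
\[
|\cV(x_0,1)-1/N|\le A(P+\delta^2).
\]
\end{cor}
\begin{proof}
The hypotheses are strict inequalities, so by (F1) it suffices to treat manifolds. Suppose that the statement fails on $M_i$ with $A=i$. After passing to a subsequence, $(M_i,x_0)$ converges to a noncollapsed space $Z$ and each $x_j$ converges. By (F1) and (F2), $Z$ is a cone of volume ratio $1/N$, and the limit points lie in its set of vertices $\Real^\ell\times\{o\}$.

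A closed ball of radius $2$ in $\Real^{k-1}$ contains at most $(1+4/\lambda)^{k-1}\le Q(\lambda)$ points with mutual distances at least $\lambda$. So the limit points span an affine space of dimension at least $k$. By (F3), $Z=C_\Gamma$. The volume ratio forces $|\Gamma|=N\geq 2$, and hence $\ell=k$. After relabeling $x_1,\dots,x_{Q(\lambda)}$, we are in the setting of Proposition \ref{prop:volume}, with $\eps\le P+\delta^2$. This contradicts $|\cV(x_0,1)-1/N|>i(P+\delta^2)$.
\end{proof}

\section{Generic Uniqueness}
Let $X$ be as in Theorem \ref{thm:main}. For an integer $N\ge2$, let $X_N=\{\Theta=1/N\}$, and for $x\in X_N$ set
\[
D(x,r)=1/N-\cV(x,r).
\]
This function takes values in $[0,1]$, is nondecreasing in $r$, and tends to zero with $r$. Call $x\in X_N$ \emph{slow} if there is no $\gamma>0$ for which $D(x,r)=O(r^\gamma)$ as $r\to0$.

Let $\mathcal E$ be the union of $S^{n-5}$ and the slow points of all the $X_N$. By (F3), each $x\notin\mathcal E$ has some $C_\Gamma$ as a tangent cone. If $\Gamma$ is trivial, the conclusions of Theorem \ref{thm:main} at $x$ follow from (F4). Otherwise $x\in X_{|\Gamma|}$ and $x$ is not slow. The theorem is therefore reduced to the next two propositions.

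\begin{prop}\label{prop:slow}
The slow points of $X_N$ form a set of Hausdorff dimension at most $k-1=n-5$.
\end{prop}
\begin{proof}
Fix $0<\lambda<\frac14$. Let $Q=Q(\lambda)$, let $A$ be given by Corollary \ref{cor:gap}, and set $\eta=1/(4A)$ and $r_j=(2\lambda)^j$. Say that $j\geq 0$ is \emph{good} for $x\in X_N$ if
\begin{equation}\label{eq:good}
r_j\le D(x,r_j),\qquad D(x,Ar_j)\le(1+\eta)D(x,r_j/A),\qquad D(x,Ar_j)<\eta.
\end{equation}

\emph{Step 1: if $Y\subset X_N$ has diameter at most $r_j$, and $j$ is good for every point of $Y$, then $Y$ is covered by $Q$ sets of diameter at most $r_{j+1}$.} Otherwise $Y$ contains points $x_0,\dots,x_Q$ with mutual distances greater than $\lambda r_j$. Label them so that $D_0=D(x_0,r_j)$ is the largest of the numbers $D(x_l,r_j)$. We apply Corollary \ref{cor:gap} to $(X,r_j^{-1}d)$ with $\delta=r_j$. By \eqref{eq:good}, we have $0<\delta\le D_0<\eta$ and $P\le\eta D_0$. So the corollary applies and gives
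\[
D_0\le A(\eta D_0+\delta^2)\le2A\eta D_0=D_0/2,
\]
which is absurd.

\emph{Step 2: if $x$ is slow and $\sigma>0$, then for infinitely many $J$, all but at most $\sigma J$ of the indices $0\le j<J$ are good for $x$.} Let $0<\gamma<1$. Since $x$ is slow and $D$ is monotone, there are infinitely many $J$ with $D(x,r_J/A)\ge r_J^\gamma$. Fix such a $J$.

The first condition in \eqref{eq:good} holds whenever $\gamma J\le j<J$. The third fails for only finitely many $j$, and their number does not depend on $J$. For the second, note that no point lies in more than $m_0=m_0(\lambda,A)$ of the intervals $[r_j/A,Ar_j]$. Hence
\[
\sum_{j<J}\log\frac{D(x,Ar_j)}{D(x,r_j/A)}\le m_0\log\frac1{D(x,r_J/A)}\le m_0\gamma J\log\frac1{2\lambda}.
\]
The terms of the sum are nonnegative, and each failure of the second condition contributes at least $\log(1+\eta)$. In total, at most $C(\lambda,A)\gamma J$ indices fail to be good when $J$ is large. Taking $\gamma$ small proves the claim.

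\emph{Step 3: the covering.} By volume comparison, there is $Q'=Q'(n,\lambda)$ such that every subset of $X$ of diameter at most $r_j$ is covered by $Q'$ sets of diameter at most $r_{j+1}$. Choose $\sigma>0$ with $(Q')^\sigma\le2$, and fix a set $Y\subset X_N$ of diameter at most one.

Let $Y_J$ consist of the points of $Y$ for which at most $\sigma J$ indices $j<J$ fail to be good. Divide $Y_J$ into at most $2^J$ classes, according to which indices fail. We cover each class by subdividing $J$ times, using Step 1 at the good indices. This takes at most $Q^J(Q')^{\sigma J}$ sets of diameter at most $r_J$. So $Y_J$ is covered by $(4Q)^J$ such sets.

By Step 2, every slow point of $Y$ lies in infinitely many $Y_J$. The slow points of $Y$ therefore have $\cH^t$-measure zero as soon as $\sum_J(4Q)^Jr_J^t<\infty$. Their dimension is thus at most
\[
\frac{\log(4Q(\lambda))}{\log(1/(2\lambda))},
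\]
which tends to $k-1$ as $\lambda\to0$. Since $X_N$ is a countable union of such sets $Y$, the proof is complete.
\end{proof}

\begin{prop}\label{prop:unique}
Suppose that $x\in X_N$ is not slow and that one tangent cone at $x$ is $C_\Gamma$. Then every tangent cone at $x$ is isometric to $C_\Gamma$.
\end{prop}
\begin{proof}
We first show that every tangent cone splits off $\Real^k$. Let $m=2k$. For points $x_0=x,x_1,\dots,x_m$, let $\mathbf d=(d_{jl})_{0\le j<l\le m}$ be the array of their mutual distances. Let $\Psi$ be a smooth compactly supported function of such arrays, which vanishes unless $d_{0l}\le2$ for all $l$. Define
\[
I(r)=r^{-nm}\int_{X^m}\Psi(\mathbf d/r)\,d\cH^n(x_1)\cdots d\cH^n(x_m).
\]
We claim that, for small $r$ and $\frac12\le t\le1$,
\begin{equation}\label{eq:dini}
|I(tr)-I(r)|\le C\big(D(x,60r)+r^2\big)^{1/2},
\end{equation}
where $C$ does not depend on $r$.

By (F1) and scaling, it suffices to prove that $|I'(t)|\le C\sqrt\eps$ for $\frac12\le t\le1$ on a manifold as in Lemma \ref{lem:poisson}, with $\nu=1/(2N)$. Let $v$ be the function given by that lemma. The vector field $W=(\nabla v(x_1),\dots,\nabla v(x_m))$ on $B_{50}(x)^m$ has divergence $nm$. With $\Psi$ and its derivatives $\Psi_{jl}$ evaluated at $\mathbf d/t$, we have
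\[
t^{nm+1}I'(t)=-\int\big(nm\Psi+t^{-1}\Psi_{jl}\,d_{jl}\big),\qquad
0=\int\big(nm\Psi+t^{-1}\Psi_{jl}\,W(d_{jl})\big).
\]
The second identity is the divergence theorem for the Lipschitz vector field $\Psi(\mathbf d/t)W$. Adding the two gives
\[
|I'(t)|\le C\sum_{j<l}\int_{B_2(x)^m}|W(d_{jl})-d_{jl}|.
\]
If $j=0$, the integrand is at most $|\nabla q|(x_l)$. If $j\ge1$, the first variation formula bounds it, almost everywhere, by the integral of $|\Hess v-g|$ along the minimizing geodesic from $x_j$ to $x_l$. The segment inequality and \eqref{eq:poisson} now give $|I'(t)|\le C\sqrt\eps$, and \eqref{eq:dini} follows.

Since $x$ is not slow, the right-hand side of \eqref{eq:dini} is summable over dyadic $r$. So $I(r)$ converges as $r\to0$. By (F1), the integral of $\Psi(\mathbf d)$ has the same value on every tangent cone at $x$.

Let $\mathbf d_0$ be the array given by the origin and the points $\pm e_1,\dots,\pm e_k$ of $\Real^k\times\{0\}\subset C_\Gamma$. Take $\Psi\ge0$ with $\Psi(\mathbf d_0)>0$ and with support in an arbitrarily small neighborhood of $\mathbf d_0$. Its integral is positive on $C_\Gamma$, and hence on every tangent cone $Z$ at $x$. By compactness, $Z$ contains a configuration, based at its vertex, whose array is exactly $\mathbf d_0$. Each pair of points at distance $2$ in this configuration spans a line through the vertex. This line lies in the factor $\Real^\ell$ of (F2), and the remaining distances show that the $k$ lines are orthogonal. Thus $\ell\ge k$. By (F3), $Z=C_{\Gamma'}$ for some $\Gamma'$, and $|\Gamma'|=N$ because $\Theta(x)=1/N$.

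We finish with the continuity argument of \cite{BW}. The group $O(4)$ has finitely many conjugacy classes of subgroups of order $N$, so there are only finitely many possible cones $C_{\Gamma'}$. Choose pairwise disjoint open neighborhoods of their isometry classes in the pointed Gromov--Hausdorff topology. By Gromov's compactness theorem, $(X,r^{-1}d,x)$ lies in the union of these neighborhoods for all small $r$. It depends continuously on $r$, so it stays in one of them, which must be the neighborhood of $C_\Gamma$. Hence every tangent cone at $x$ is $C_\Gamma$.
\end{proof}

\end{document}
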